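\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{exam}{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Sharp continuity of FIO on Lie groupoids]{Sharp continuity of Fourier integral operators on Lie groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lescure and Vassout proved that a Fourier integral operator of order zero on a Lie groupoid $G$ is a multiplier of $C^*(G)$ when its Lagrangian $\Lambda$ is locally invertible. We study what happens without this hypothesis. When the projections of $\Lambda$ to $A^*G$ have corank at most one, we compute the exact loss of derivatives from a Newton polygon. When they have types at most $k$ and $l$, we prove continuity with the optimal loss $\frac12(1+\frac1k+\frac1l)^{-1}$, endpoint included. For pair groupoids this proves conjectures of Greenleaf and Seeger and of Comech on degenerate Fourier integral operators. In corank $\kappa$ the loss lies between $\kappa/6$ and $\kappa/2$, so local invertibility is necessary for continuity at order zero.
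\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A Fourier integral operator of order zero is bounded on $L^2$ when its canonical relation is locally a graph. When the two projections of the relation are singular, derivatives are lost. This happens for averages over curves and for restricted X-ray transforms, and finding the exact loss is an old problem.

Lescure and Vassout \cite{LV} built a calculus of Fourier integral operators on any Lie groupoid $G$. Canonical relations are replaced by $G$-relations, which are conic Lagrangian submanifolds $\Lambda$ of the symplectic groupoid $T^*G\rightrightarrows A^*G$, and the two projections by the range and source maps $r_\Gamma,s_\Gamma:\Lambda\to A^*G$. Their calculus leads to a continuity theorem: if both maps are local diffeomorphisms, then compactly supported operators of order zero are multipliers of $C^*(G)$. The same hypothesis is made in the sequel \cite{LV2}, and we know of no result for general groupoids without it.

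It is therefore natural to ask for the \emph{loss} $\ell(\Lambda)$, the infimum of the $\ell$ such that all operators of order $-\ell$ associated with $\Lambda$ are multipliers of $C^*(G)$. We determine it whenever the projections have corank at most one. Near $p\in\Lambda$ there are then a Jacobian $h$ and two vector fields $X,Y$ which span the kernels of the projections where $h=0$. The words in $X,Y$ that do not annihilate $h$ at $p$ define a Newton polygon, whose boundary meets the diagonal at a point $(D(p),D(p))$. With no further hypothesis, we prove in Theorem \ref{thm:main} that
\begin{equation}\label{eq:loss}
 \ell(\Lambda)=\sup_{p\in\Lambda}\Big(\frac12-\frac1{2D(p)}\Big).
\end{equation}
The next question is continuity at the critical order. Suppose that $r_\Gamma$ and $s_\Gamma$ have types at most $k$ and $l$, where $1\le k,l\le\infty$. Folds have type $1$, cusps have type $2$, and the bound $\infty$ is no condition. We prove continuity at the order $-\ell(k,l)$, where
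\begin{equation}\label{eq:lkl}
 \ell(k,l)=\frac12\Big(1+\frac1k+\frac1l\Big)^{-1}.
\end{equation}
This is optimal for every $k$ and $l$. Finally, in arbitrary corank $\kappa$ we show that $\kappa/6\le\ell(\Lambda)\le\kappa/2$, which extends bounds of H\"ormander \cite[Section 25.3]{Ho} to groupoids.

The first two results are new already on manifolds. For oscillatory integral operators on the line, the Newton polygon theorem is due to Phong and Stein \cite{PS} for analytic phases, and to Rychkov \cite{Ry} and Greenblatt \cite{Gr} for smooth ones. Radon transforms in the plane were treated, up to endpoints, by Seeger \cite{Se}. The polygon in \eqref{eq:loss} is the one used in dimension two by Greenleaf and Seeger \cite[Sections 2.5 and 3]{GSsurvey}. In higher dimensions, sharp results were confined to low types. The loss \eqref{eq:lkl} was obtained for $k=l=1$ by Melrose and Taylor \cite{MT}, for $k=1$, $l=\infty$ by Greenleaf and Seeger \cite{GSfold}, and for $k=1$, $l<\infty$ by Comech \cite{Cofold}. The case $k=l=2$ is due to Comech and Cuccagna \cite{CC} up to the endpoint, and to Greenleaf and Seeger \cite{GSlow} at the endpoint. The cases $k=2,3$, $l=\infty$, with a simple drop of rank, are in \cite{GScusp,GSlow}. The general exponent \eqref{eq:lkl} was proposed by Comech \cite{Codamp}, who proved a weaker bound. The case $l=\infty$ was conjectured for Morin singularities in \cite{GSlow}, and its counterpart $k=l$ for averages over curves in \cite[Section 2.3]{GSsurvey}.

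The usual method cuts the operator according to the size of $h$. At frequency $\lambda$, the uncertainty principle stops this process at $|h|\sim\lambda^{-1/2}$, which is enough only if $1/k+1/l\ge1$. We do not cut symbols. We regard $X,Y$ as a unitary connection on a Hilbert bundle over the plane, whose curvature quantizes $\lambda h$, and we build cutoffs from all the covariant derivatives of the curvature at once. By the Jacobi identity, these cutoffs almost commute at every scale. A stopping time argument then refines the scale in the direction of $X$ or of $Y$, according to which derivative dominates. The use of two scales and of bidegrees of commutators is inspired by \cite{Se} and by Tao and Wright \cite{TW}. Microlocalizing with respect to all iterated commutators is in the spirit of Helffer and Nourrigat \cite{HN}.

Two questions are left open. We do not decide whether the infimum \eqref{eq:loss} is attained when it is not given by \eqref{eq:lkl}. We also give no exact formula in corank at least two, where the problem contains that of uniform estimates for scalar oscillatory integrals in several variables.

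Section \ref{sec:prelim} contains the geometric preliminaries. Section \ref{sec:conn} proves two estimates for connections, using only Hilbert space arguments. Section \ref{sec:oio} applies them to oscillatory integral operators and gives the matching lower bounds. Section \ref{sec:gpd} transfers these results to groupoids, and Section \ref{sec:ex} gives examples.

\section{Definitions and preliminaries}\label{sec:prelim}

\subsection{$G$-relations, loss of derivatives}
Let $G\rightrightarrows G^{(0)}$ be a Hausdorff, second countable Lie groupoid, with $n=\dim G$ and $n_0=\dim G^{(0)}$. We use the vocabulary of \cite{LV}. A $G$-relation is a conic Lagrangian submanifold of $\Gamma=T^*G$ on which $r_\Gamma$ and $s_\Gamma$ avoid the zero section of $A^*G$. A local $G$-relation $\Lambda$ is a countable union of $G$-relations, called patches, and a point of $\Lambda$ will always mean a point of a given patch. By \cite[Section 4.3]{LV}, $\Lambda$ is locally invertible exactly when $r_\Gamma$ and $s_\Gamma$ are local diffeomorphisms on $\Lambda$. We put
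\[
 \cF^m(\Lambda)=I_c^{m+(n-2n_0)/4}(G,\Lambda;\Omega^{1/2}),
\]
so that pseudodifferential operators have their usual order, and we trivialize $\Omega^{1/2}$ by a smooth Haar system. Modulo $C_c^\infty(G)$, an element of $\cF^m(\Lambda)$ is a finite sum of integrals
\begin{equation}\label{eq:A}
 A(\gamma)=\int_{\RR^N}e^{i\phi(\gamma,\theta)}a(\gamma,\theta)\,d\theta,\qquad a\in S^{m+(n-n_0-N)/2}.
\end{equation}
Here $\phi$ is a non-degenerate phase parametrizing a patch, and $a$ is supported in a cone with compact base inside the domain of $\phi$.

\begin{defn}
The loss of $\Lambda$ is $\ell(\Lambda)=\inf\{\ell\ ;\ \cF^{-\ell}(\Lambda)\subset\cM(C^*(G))\}$, where $\cM$ denotes the multiplier algebra and $C^*(G)$ the full $C^*$-algebra.
\end{defn}

\subsection{Types and Newton polygons}
A \emph{word} is a finite, possibly empty, sequence $I$ of letters $X,Y$. Its length is $|I|$. If it contains $a$ letters $X$ and $b$ letters $Y$, we set, for $\delta,\omega\in(0,\infty)^2$,
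\[
 \deg I=(a+1,b+1),\qquad \delta^I=\delta_1^{a+1}\delta_2^{b+1},\qquad \omega(I)=\omega\cdot\deg I .
\]
Let $\pi_L,\pi_R$ be maps from one manifold to manifolds of the same dimension. Assume that they have corank at most one at $p$, and that their Jacobians both equal a function $h$ up to non-vanishing factors. A \emph{kernel field} for $\pi_L$ is a non-vanishing vector field $X$ near $p$ such that $d\pi_L(X)$ is divisible by $h$. In coordinates where $\pi_L(y',y'')=(y',g(y))$ with $y''\in\RR$, one can take $\partial_{y''}$, and every kernel field has the form $b\,\partial_{y''}+hZ$. Let $Y$ be a kernel field for $\pi_R$. For a word $I=V_1\cdots V_j$, put $h_I=V_1\cdots V_jh$.

\begin{defn}
The Newton polygon at $p$ is the convex hull of the quadrants $\deg I+[0,\infty)^2$ with $h_I(p)\ne0$. The number $D(p)\in[1,\infty]$ is the least $D$ such that $(D,D)$ belongs to it, and is $\infty$ if the polygon is empty. The type of $\pi_L$ at $p$ is the least $k$ with $X^kh(p)\neq0$, and the type of $\pi_R$ is the least $l$ with $Y^lh(p)\ne0$. They may be infinite.
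\end{defn}

The polygon has finitely many vertices, and the types can be read on it. The following invariance is implicit in \cite[Section 2.5]{GSsurvey}.

\begin{lem}
The polygon does not depend on the choice of $h,X,Y$.
\end{lem}
\begin{proof}
We may assume $h(p)=0$. Give the letters weights $\omega_1,\omega_2>0$, and let $o(g)$ be the least total weight of a word which does not annihilate $g$ at $p$. Then $o(gg')\ge o(g)+o(g')$. For $X'=bX+hZ$ this gives $o(X'g)\ge\min(o(g)-\omega_1,o(h))$, and similarly for $Y'$. By induction, a word in $X',Y'$ of weight less than $o(h)$ annihilates every multiple of $h$ at $p$. By symmetry, $o(h)$ is independent of all choices. As a function of $\omega$, it determines the polygon.
\end{proof}

\subsection{The canonical relation attached to a $G$-relation}
For a $G$-relation $\Lambda$, we set
\begin{equation}\label{eq:C}
 \cC=\{(p,q)\in\Lambda\times T^*G\ ;\ s_\Gamma(p)=r_\Gamma(q)\},\quad \pi_L(p,q)=pq,\quad\pi_R(p,q)=q .
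\end{equation}

\begin{prop}\label{prop:C}
The map $(\pi_L,\pi_R)$ embeds $\cC$ as a canonical relation in $T^*G\times T^*G$. The maps $r_\Gamma|_\Lambda$ and $s_\Gamma|_\Lambda$ have the same corank, and the same Jacobian up to a non-vanishing factor. Their corank at $p$ is that of $\pi_L$ and $\pi_R$ at any $(p,q)\in\cC$. If it is at most one, the Newton polygons at $p$ and at $(p,q)$ coincide.
\end{prop}
\begin{proof}
We have $\dim\cC=2n$ and $p=\pi_L\pi_R^{-1}$. Since $\Lambda$ and the graph of the multiplication are Lagrangian, the symplectic form has the same pull-back by $\pi_L$ and $\pi_R$. So $\cC$ is a canonical relation, and its projections have the same corank and, in symplectic coordinates, the same Jacobian.

The map $\pi_R$ is the base change of $s_\Gamma|_\Lambda$ along the submersion $r_\Gamma:T^*G\to A^*G$. Hence $\pi_R=s_\Gamma|_\Lambda\times\mathrm{id}$ in a local trivialization of $\cC\to\Lambda$. Using $(p,pq)$ as variables, we see that $\pi_L=r_\Gamma|_\Lambda\times\mathrm{id}$ in another one. So the coranks agree, Jacobians pull back to Jacobians, and kernel fields lift to kernel fields. The functions $h_I$ on $\cC$ are then pulled back from $\Lambda$.
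\end{proof}

\subsection{Weighted Darboux coordinates}
The next lemma is used only for the lower bounds. Its proof combines the privileged coordinates of sub-Riemannian geometry \cite{Be} with Moser's method. When coordinates carry positive weights, the \emph{order} of a function is the least weight of a monomial in its Taylor series at $0$.

\begin{lem}\label{lem:darboux}
Consider finitely many real functions $g$ near a point $0$ of a symplectic manifold, with weights $\omega(g)>0$. Assume that every iterated Poisson bracket of total weight less than $1$, including the functions themselves, vanishes at $0$. Then there are Darboux coordinates $(x_i,\xi_i)$ centered at $0$, with weights $(\nu_i,1-\nu_i)$ in $(0,1)^2$, in which each $g$ has order at least $1-\omega(g)$.
\end{lem}
\begin{proof}
First consider finitely many vector fields with positive weights, whose iterated brackets span the tangent space at $0$. Let $E_\nu$ (resp.\ $E_{<\nu}$) be spanned by the values at $0$ of the brackets of weight at most $\nu$ (resp.\ less than $\nu$). Choose brackets $Z_1,\dots,Z_{2m}$, of weights $\mu_i$, giving a basis adapted to this flag. Use the coordinates $w\mapsto e^{w_{2m}Z_{2m}}\circ\cdots\circ e^{w_1Z_1}(0)$, where $w_i$ has weight $\mu_i$, so that $\partial^af(0)=Z_1^{a_1}\cdots Z_{2m}^{a_{2m}}f(0)$.

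If $W_1,\dots,W_j$ are brackets, then $W_1\cdots W_jf(0)$ is a combination of derivatives $\partial^af(0)$ of no larger weight. This follows by induction on $j$: the factors can be permuted modulo shorter products, and the leftmost one can be replaced by a combination of the $Z_i$ of no larger weight. Therefore $\ord f$ is the least weight of a product of the given fields which does not annihilate $f$ at $0$.

Apply this to the Hamiltonian fields $H_g$ together with a frame of weight $1/2$. We get coordinates $w_i$ of weights $\mu_i\le1/2$. Add the functions $w_i$ to our family, with $\omega(w_i)=1-\mu_i$. The hypothesis persists. Indeed, a new bracket of weight less than $1$ contains only one $w_i$, so it is a combination of terms $H_g\cdots H_{g'}w_i$ with $\omega(g)+\dots+\omega(g')<\mu_i$.

Now apply the construction to the Hamiltonian fields of the enlarged family. For $0<\nu\le1/2$, the space $E_{<\nu}$ has not changed, and by the hypothesis it is symplectically orthogonal to $E_{1-\nu}$. The latter contains the $2m-\dim E_{<\nu}$ independent vectors $H_{w_i}(0)$ with $\mu_i\ge\nu$. So $E_{1-\nu}=E_{<\nu}^\perp$, and the flag has an adapted symplectic basis in which conjugate vectors have weights adding up to $1$.

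From now on $Z_i$, $\mu_i$ and $\ord$ refer to this second construction. By the hypothesis, every Poisson bracket of weight $\omega$ has order at least $1-\omega$. In particular the symplectic form $\sigma$ satisfies $\ord\sigma(Z_i,Z_j)\ge1-\mu_i-\mu_j$. Let $\Delta_\eps$, $0<\eps\le1$, be the weighted dilations. The fields $\eps^{\mu_i}\Delta_\eps^*Z_i$ are bounded in $C^\infty$ near $0$ and give the standard basis at $0$. Hence $\sigma_\eps=\eps^{-1}\Delta_\eps^*\sigma$ is bounded in $C^\infty$ near $0$. A linear change of coordinates respecting the flag preserves this fact and the orders, and achieves $\sigma_\eps(0)=\sigma_0:=\sum d\xi_i\wedge dx_i$.

Moser's construction, with the radial homotopy operator, gives a germ $\varrho$ with $\varrho^*\sigma=\sigma_0$. It commutes with linear maps and with multiplying the forms by a constant. So $\Delta_\eps^{-1}\varrho\Delta_\eps$ is the map obtained from $\sigma_\eps$, and is bounded in $C^\infty$ near $0$. It follows that $\ord(g\circ\varrho)\ge\ord g\ge1-\omega(g)$.
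\end{proof}

\section{Unitary connections in the plane}\label{sec:conn}

Let $\cH$ be a Hilbert space. A \emph{connection} is a pair of operators
\[
 X=\partial_t-iQ_1(s,t),\qquad Y=\partial_s-iQ_2(s,t)
\]
on $C^\infty(\RR^2,\cH)$, where $Q_1,Q_2$ are norm smooth functions with bounded self-adjoint values. For an operator valued function $b$ we put $\nabla_Xb=[X,b]$ and $\nabla_Yb=[Y,b]$, and we define $\nabla_I$ for a word $I$ by composition. The curvature $F=i[X,Y]$ and its derivatives $F_I=\nabla_IF$ are self-adjoint. The Jacobi identity gives
\begin{equation}\label{eq:jacobi}
 [F_I,b]=\sum_{|J|=|I|+2}c_{IJ}\nabla_Jb,
\end{equation}
with universal constants. Conjugating by parallel transport, we can achieve either $X=\partial_t$ or $Y=\partial_s$. Sections $u,v$ are taken in $C_c^\infty(\RR^2,\cH)$, with the $L^2$ scalar product, and
\[
 \|u\|_Y=\|u\|+\|Yu\|,\qquad\|v\|_X=\|v\|+\|Xv\| .
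\]
The connection \emph{at scale} $\delta=(\delta_1,\delta_2)$ is $(\delta_1X,\delta_2Y)$, in the variables $t/\delta_1$, $s/\delta_2$. Its curvature derivatives are the $\delta^IF_I$. Our bilinear inequalities are not affected by the constant Jacobian of this change of variables.

\subsection{A functional calculus for the curvature}
The connections and parameters below vary in families, and all constants are uniform. Operator norms are suprema over $\RR^2$. We call $b$ \emph{regular} if $\|\nabla_Jb\|\le C_J$ for every word $J$. Regular functions form a $*$-algebra, and a uniformly bounded inverse of a regular function is regular. A function which is regular at some scale is regular, with the same constants, at all smaller scales.

Let $B$ be self-adjoint and $g\in C_c^\infty(\RR)$. Fourier inversion and the formula
\begin{equation}\label{eq:duhamel}
 [V,e^{i\tau B}]=i\int_0^\tau e^{i\tau'B}[V,B]e^{i(\tau-\tau')B}d\tau'
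\end{equation}
show that $\|[g(B),b]\|\le C\|[B,b]\|$. They also show that $g(B)$ is regular if $B$ is, and that $M[g(B),b]$ is regular if $B$ and $M[B,b]$ are.

Fix a finite set $\cW$ of words. Let $M\ge1$, and assume
\begin{equation}\label{eq:H1}
 \|F_I\|\le C_IM\qquad\text{for }I\notin\cW .
\end{equation}
Nothing is assumed for $I\in\cW$. Add an index $*$, put $\cW_*=\cW\cup\{*\}$ and $F_*=M$, and define, for $\alpha,\beta$ words or $*$,
\[
 R=\Big(\sum_{\alpha\in\cW_*}F_\alpha^2\Big)^{-1},\qquad\Pi_{\alpha\beta}=F_\alpha RF_\beta,\qquad P=\Pi_{**}=M^2R .
\]

\begin{lem}\label{lem:calc}
Let $b$ be regular.
\begin{enumerate}
\item $\Pi_{\alpha\beta}$ and $[F_\alpha,b]$ are regular, and $[\Pi_{\alpha\beta},b]=O(1/M)$.
\item $\sum_{\alpha\in\cW_*}\Pi_{\alpha\alpha}=1+O(1/M)$.
\item $M^{-j}P^jF_\alpha^j$ is regular for every $j\ge0$.
\item $\|P^{1/2}bw\|+\|(\nabla_JP)w\|+M\|[P,b]w\|\le C_J\|P^{1/2}w\|$ for $w\in\cH$.
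\end{enumerate}
\end{lem}
\begin{proof}
We have $\|F_\alpha R^{1/2}\|\le C_\alpha$ and $\|R^{1/2}\|\le1/M$. For a letter $V$, with $F_{V*}=0$,
\[
 \nabla_V(F_\alpha R)=F_{V\alpha}R-\sum_{I\in\cW}\big(\Pi_{\alpha,VI}\,F_IR+\Pi_{\alpha I}\,F_{VI}R\big).
\]
So the derivatives of $\Pi_{\alpha\beta}$ are polynomials in operators of the same kind, and $\Pi_{\alpha\beta}$ is regular. Likewise $\nabla_JP$ is a sum of terms $b'MF_\beta R$ with $b'$ regular, which bounds the second term in (4). By \eqref{eq:jacobi}, $[F_\alpha,b]$ is regular. Hence
\[
 [R,b]=-\sum_{I\in\cW}R\big(F_I[F_I,b]+[F_I,b]F_I\big)R=R^{1/2}\,O(1/M)\,R^{1/2}.
\]
This completes (1) and bounds the third term in (4). For the first term, note that $\|R^{-1/2}b^*w\|^2=\sum_{\cW_*}\|F_\alpha b^*w\|^2\le C\|R^{-1/2}w\|^2$, and take adjoints.

Assertion (2) follows from $\sum\Pi_{\alpha\alpha}=1+M^{-1}\sum[\Pi_{\alpha*},F_\alpha]$. Finally, repeated commutation gives
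\begin{equation}\label{eq:move}
 bF_\alpha^j=\sum_{i\le j}F_\alpha^ib_i,\qquad b_i\text{ regular}.
\end{equation}
Since $P^{j+1}F_\alpha^{j+1}=MP^j\Pi_{*\alpha}F_\alpha^j$, assertion (3) follows by induction.
\end{proof}

Let $c_0=1/(8\#\cW_*)$, and fix a smooth $\vartheta:\RR\to[0,1]$ equal to $0$ on $(-\infty,c_0]$ and to $1$ on $[2c_0,\infty)$. For $\alpha\in\cW_*$ we have $0\le\Pi_{\alpha\alpha}\le1$, so $\vartheta(\Pi_{\alpha\alpha})^2\ge\Pi_{\alpha\alpha}-2c_0$. By (2), $Z=\sum_{\cW_*}\vartheta(\Pi_{\alpha\alpha})^2\ge1/2$ when $M$ is large. We obtain a regular partition of unity:
\begin{equation}\label{eq:partition}
 \chi_\alpha=\vartheta(\Pi_{\alpha\alpha})Z^{-1/2},\qquad\sum_{\alpha\in\cW_*}\chi_\alpha^*\chi_\alpha=1 .
\end{equation}
For every $j$ we can write $\chi_\alpha=b\,\Pi_{\alpha\alpha}^jZ^{-1/2}$ with $b$ regular.

\subsection{Two estimates at a fixed scale}
In this subsection $\cW$ is the set of words of length at most $N$, and \eqref{eq:H1} is strengthened to
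\begin{equation}\label{eq:H2}
 \|F_I\|\le C_I\qquad\text{for }|I|>N .
\end{equation}
The first estimate is an operator version of a simple fact: the logarithmic derivative of a polynomial is large only near its roots.

\begin{lem}\label{lem:sparse}
Let $\alpha\in\cW$ begin with $X$, let $b$ be regular and $e=\chi_\alpha b$. For $K\ge1$ and $M\ge M_0(K)$,
\[
 \sum_{j\le2}\int_\Sigma\|(\nabla_X^je)w\|^2dt\le C\|w\|_\cH^2
\]
whenever $\Sigma$ is a segment of length $K$ in the $t$ direction and $Xw=0$ on $\Sigma$. Here $M_0$ does not depend on $b$, while $C$ does not depend on $K$ and is at most a constant times the square of the sum of finitely many $\|\nabla_Jb\|$.
\end{lem}
\begin{proof}
Take $X=\partial_t$ and $\Sigma=[0,K]$. Write $\chi_\alpha$ with a factor $\Pi_{\alpha\alpha}^3$. Each term of $\nabla_X^je$ then contains an undifferentiated $\Pi_{\alpha\alpha}$, which Lemma \ref{lem:calc}(1) lets us move to the right. So the integrand is at most $C\scal{\Pi_{\alpha\alpha}w}{w}+CM^{-2}\|w\|^2$, and it suffices to prove that
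\begin{equation}\label{eq:sparse}
 \Big\|\int_0^K\Pi_{\alpha\alpha}\,dt\Big\|\le4N^2+1\qquad\text{for large }M .
\end{equation}
Let $\mathbf F$ be the column $(F_\beta)_{\beta\in\cW_*}$. By \eqref{eq:H2}, $\mathbf F'=\mathsf N\mathbf F+O(1)$, where $(\mathsf N\xi)_I=\xi_{XI}$ for $|I|<N$ and the other components are zero. The matrix $\Pi=\mathbf FR\mathbf F^*$ is an orthogonal projection, and
\[
 \Pi'=(1-\Pi)\mathsf N\Pi+\Pi\mathsf N^*(1-\Pi)+O(1/M).
\]
Suppose that \eqref{eq:sparse} fails along a sequence of connections with $M\to\infty$. Pass to the $C^*$-algebra of bounded sequences of operators modulo those tending to zero. There $\Pi$ solves the differential equation exactly. By Lemma \ref{lem:calc}(1), the entries of $\Pi(0)$ generate a commutative unital $C^*$-algebra. By uniqueness for differential equations, it contains the entries of every $\Pi(t)$. By Lemma \ref{lem:calc}(2), a character sends $\Pi(0)$ to the projection on a line $\mathbb C\xi$. By uniqueness again, it sends $\Pi(t)$ to the projection on $\mathbb C\xi(t)$, where $\xi(t)=e^{t\mathsf N}\xi$.

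Write $\alpha=XI$. Then $\xi_\alpha=\xi_I'$, and $\xi_I$ is a polynomial of degree at most $N$. Either $\xi_\alpha=0$, or
\[
 \frac{|\xi_\alpha(t)|^2}{|\xi(t)|^2}\le\min\Big(1,\Big|\frac{\xi_I'(t)}{\xi_I(t)}\Big|^2\Big)\le\sum_{\xi_I(z)=0}\min\Big(1,\frac{N^2}{|t-z|^2}\Big).
\]
The integral is at most $4N^2$ for every character, a contradiction.
\end{proof}

The second estimate uses oscillation where the curvature itself dominates.

\begin{lem}\label{lem:osc}
With $\chi=\vartheta(\Pi_{\emptyset\emptyset})$, we have
$|\scal{u}{\chi v}|\le C\big(M^{-1}\log 2M\big)^{1/2}\|u\|_Y\|v\|_X$.
\end{lem}
\begin{proof}
By a partition of unity in $s$, we may assume that $u,v$ are supported in a strip of small fixed width $\eta$. Take $Y=\partial_s$ and $X=\partial_t-iQ$, so that $F=-\partial_sQ$. We omit $t$ from the notation. For $s$ and $s'=s+\tau$ in the strip, Taylor's formula and \eqref{eq:H2} give
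\[
 \frac{Q(s)-Q(s')}{\tau}=L+O(1),\qquad L=\sum_{j\le N}\frac{\tau^j}{(j+1)!}F_{Y^j}(s).
\]
The function $LRF=\Pi_{\emptyset\emptyset}+O(\tau)$ is regular. Let $g\ge0$ be smooth, equal to $1$ on $[0,c_0/2]$ and to $0$ on $[c_0,\infty)$. If $\eta$ is small, $k=LRF+g(\Pi_{\emptyset\emptyset})$ has a regular inverse. Put $b=RFk^{-1}\chi$. Then $Mb$ is regular, and since $g(\Pi_{\emptyset\emptyset})\chi=0$, we have $Lb=\chi-[g(\Pi_{\emptyset\emptyset}),k^{-1}]\chi$. Hence
\[
 \chi(s)=\tau^{-1}(Q(s)-Q(s'))\,b(s)+O(1/M).
\]
For sections $w_1$ on the line $s$ and $w_2$ on the line $s'$, integration of $\partial_t\scal{w_1}{w_2}_\cH$ gives
\[
 \Big|\int\scal{(Q(s)-Q(s'))w_1}{w_2}_\cH\,dt\Big|\le\|Xw_1\|\|w_2\|+\|w_1\|\|Xw_2\|,
\]
with norms in $L^2(dt)$. Let $w=\chi v$ and $\nu(s)=\|v(s)\|+\|Xv(s)\|$, and take $w_1=bv(s)$, $w_2=w(s')$. We obtain
\[
 \Big|\int\scal{w(s)}{w(s')}_\cH\,dt\Big|\le C\min\Big(1,\frac1{M|s-s'|}\Big)\nu(s)\nu(s').
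\]
By Schur's test, $W(s)=\int_{-\infty}^sw(s')ds'$ satisfies $\|W(s)\|^2_{L^2(dt)}\le CM^{-1}\log(2M)\|v\|_X^2$ for every $s$. It remains to use $\scal uw=-\scal{Yu}{W}$.
\end{proof}

\subsection{The estimate given by a Newton polygon}
Fix $c>0$. For $\lambda\ge1$, let $E_I=\mathbf 1_{[-c\lambda,c\lambda]}(F_I)$.

\begin{thm}\label{thm:polygon}
Assume that $\|F_I\|\le C_I\lambda$ for all $|I|>N_0$. Let $\cI$ be a finite set of words, and let $(D,D)$ belong to the convex hull of the quadrants $\deg I+[0,\infty)^2$, $I\in\cI$. Then for every $\eps>0$,
\[
 |\scal uv|\le C_\eps\lambda^\eps\Big(\lambda^{-\frac1{2D}}\|u\|_Y+\sum_{I\in\cI}\|E_Iu\|\Big)\|v\|_X .
\]
The constant depends only on $\eps,c,N_0,\cI,D$ and the $C_I$.
\end{thm}
\begin{proof}
It suffices to obtain $\lambda^{3\eps}$ in place of $\lambda^\eps$. Fix an integer $N\ge\max(N_0,1/\eps)$, and let $\cW$ be the set of words of length at most $N$. Then \eqref{eq:H2} holds at every scale with $\delta_1,\delta_2\le\lambda^{-\eps}$. Let $K$ be a large constant, to be chosen last, and let $M_0$ be large enough for \eqref{eq:partition} and for Lemma \ref{lem:sparse} in both directions. In this proof, constants denoted by $C$ do not depend on $K$. Put
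\[
 M(\delta)=\delta_1\delta_2\lambda^{\frac1D-\eps}.
\]
If $M(\delta)\ge M_0$, let $\chi^\delta_\alpha$ be the partition \eqref{eq:partition} at scale $\delta$ with $M=M(\delta)$.

\emph{Step 1: a tree.} Each node $\pi$ carries a scale $\delta$ and an operator function $a_\pi$. The root carries $(\lambda^{-\eps},\lambda^{-\eps})$ and $1$. A node is \emph{terminal} if $M(\delta)<M_0$. Any other node has one child for each non-empty $I\in\cW$. This child carries $\chi_I^\delta a_\pi$, and its scale is $(\delta_1/K,\delta_2)$ if $I$ begins with $X$, and $(\delta_1,\delta_2/K)$ if $I$ begins with $Y$. The depth $|\pi|$ is at most $1+\log\lambda/\log K$. By \eqref{eq:partition},
\begin{equation}\label{eq:tree}
 \scal uv=\sum_{\pi\text{ terminal}}\scal{a_\pi u}{a_\pi v}+\sum_{\pi\text{ not terminal}}\ \sum_{\alpha\in\{\emptyset,*\}}\scal{\chi^\delta_\alpha a_\pi u}{\chi^\delta_\alpha a_\pi v}.
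\end{equation}
The cutoffs have norm at most $1$, and the scales decrease along a branch. So a product of $j$ consecutive cutoffs is regular at the last of their scales, with constants $C_Jj^{|J|}$.

\emph{Step 2: size of a node.} We claim that for a node of scale $\delta$,
\begin{equation}\label{eq:size}
 \begin{split}
 \|a_\pi v\|+\delta_1\|X(a_\pi v)\|&\le C^{1+|\pi|}(K\lambda^\eps\delta_1)^{1/2}\|v\|_X,\\
 \|a_\pi u\|+\delta_2\|Y(a_\pi u)\|&\le C^{1+|\pi|}(K\lambda^\eps\delta_2)^{1/2}\|u\|_Y .
 \end{split}
\end{equation}
By symmetry we prove the first line. We fix $s$ and take $X=\partial_t$. Suppose that $\Sigma$ is a segment of length $\rho$ and that $\int_\Sigma\|b(t)w\|^2dt\le B\|w\|^2$ for constant $w$. Then for variable $w$,
\begin{equation}\label{eq:sob}
 \int_\Sigma\|b(t)w(t)\|^2dt\le\frac{2B}\rho\int_\Sigma\big(\|w\|^2+\|\rho w'\|^2\big)dt .
\end{equation}
To see this, write $w(t)=w(t_0)+\int_{t_0}^tw'$, where $\|w(t_0)\|$ is minimal, and use Minkowski's inequality.

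Cut the product $a_\pi$ immediately to the left of each factor whose word begins with $X$. This gives $a_\pi=e_{q+1}e_q\cdots e_1$. The scales of the factors of $e_i$ all have first component $\rho_i=\lambda^{-\eps}K^{1-i}$, and $\delta_1=\rho_{q+1}$. For $i\le q$, Lemma \ref{lem:sparse} applies to $e_i$ at the scale of its leftmost factor, with a constant at most $C^{m_i}$, where $m_i$ is the number of factors of $e_i$.

Let $\tilde e_i$ be either $e_i$ or $\rho_ie_i'$. Let $B_i$ be the best constant in
\[
 \int_\Sigma\|\tilde e_q\cdots\tilde e_iw\|^2dt\le B_i\|w\|^2
\]
for constant $w$ and segments of length at most $\rho_{i-1}=K\rho_i$. For the empty product, $B_{q+1}=K\delta_1$. Divide a segment of length $K\rho_i$ into $K$ equal parts, taking $K$ to be an integer. Apply \eqref{eq:sob} on each part to the function $\tilde e_i(t)w$, and sum by Lemma \ref{lem:sparse}. We get $B_i\le C^{m_i}B_{i+1}$, hence $B_1\le C^{|\pi|}K\delta_1$. One more application of \eqref{eq:sob}, to $v$ on segments of length $\lambda^{-\eps}$, gives
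\[
 \|\tilde e_q\cdots\tilde e_1v\|^2\le C^{1+|\pi|}K\lambda^\eps\delta_1\|v\|_X^2 .
\]
Since $\|e_{q+1}\|\le1$, $\|\delta_1e_{q+1}'\|\le C|\pi|$ and $\|\delta_1a_\pi Xv\|\le\delta_1\|v\|_X$, the Leibniz rule proves \eqref{eq:size}.

\emph{Step 3: the terms of \eqref{eq:tree}.} By \eqref{eq:size} and $\delta_1\delta_2\le M_0\lambda^{\eps-1/D}$, a terminal node contributes at most
\[
 C^{1+|\pi|}KM_0^{1/2}\lambda^{2\eps-\frac1{2D}}\|u\|_Y\|v\|_X .
\]
The same bound holds for $\alpha=\emptyset$. Indeed, we apply Lemma \ref{lem:osc} at scale $\delta$ to $\chi^\delta_\emptyset a_\pi u$ and $Z^{-1/2}a_\pi v$, and use \eqref{eq:size} together with $\delta_1\delta_2/M(\delta)=\lambda^{\eps-1/D}$.

Let $\alpha=*$. By convexity, some $I\in\cI$ satisfies
\[
 \mu:=\lambda\delta^I\ge\lambda(\delta_1\delta_2)^D=(\lambda^\eps M)^D\ge\lambda^\eps M .
\]
Write $u=E_Iu+(\delta^IF_I/\mu)^Nu'$ with $\|u'\|\le c^{-N}\|u\|$, and $\chi_*^\delta=bP^NZ^{-1/2}$. Apply \eqref{eq:move} to $Z^{-1/2}a_\pi$, and then Lemma \ref{lem:calc}(3). We obtain
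\[
 \|\chi^\delta_*a_\pi u\|\le\|E_Iu\|+C^{1+|\pi|}(M/\mu)^N\|u\|\le\|E_Iu\|+C^{1+|\pi|}\lambda^{-1}\|u\|,
\]
while $\|\chi_*^\delta a_\pi v\|\le\|v\|$.

Finally, $\sum_\pi C^{1+|\pi|}\le C'\lambda^{C'/\log K}$ with $C'$ independent of $K$. We choose $K$ so that $C'/\log K\le\eps$.
\end{proof}

\subsection{The endpoint estimate}

\begin{thm}\label{thm:endpoint}
Let $1\le k,l<\infty$, and assume that $\|F_I\|\le C_I\lambda$ for all $I$. Suppose that $\|u\|_Y\le1$, $\|v\|_X\le1$, and that $\|E_Iu\|,\|E_Iv\|\le1/\lambda$ for $I=X^k$ and $I=Y^l$. Then
\[
 |\scal uv|\le C\lambda^{-\frac1{2D}},\qquad D=1+\frac{kl}{k+l}.
\]
\end{thm}
\begin{proof}
Define $\omega$ by $\omega(X^k)=\omega(Y^l)=1$. Then $0<\omega_1,\omega_2<1/2$ and $\omega_1+\omega_2=1/D$. Let $\cW=\{I\ ;\ \omega(I)<1\}$. By \emph{scale $j$} we mean $\delta=(2^{-j\omega_1},2^{-j\omega_2})$, with $M=M_j=2^{-j}\lambda$. Since $\delta^I=2^{-j\omega(I)}$, hypothesis \eqref{eq:H1} holds at each scale. Fix a constant $\bar M\ge1$ such that \eqref{eq:partition} is defined for $M\ge\bar M$, and let $j_1$ be the first index with $M_{j_1}<\bar M$. We may assume $j_1\ge1$. For $j<j_1$, write $P_j,\chi^j_\alpha$ for the operators at scale $j$, and put $P_{-1}=1$.

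\emph{Step 1.} We claim that for $0\le j<j_1$,
\begin{equation}\label{eq:average}
 \|P_j^{1/2}v\|^2\le C\delta_1,\qquad\|P_j^{1/2}u\|^2\le C\delta_2 .
\end{equation}
This is a positive commutator argument of Kato--Putnam type. Let $B=F_{X^{k-1}}/\lambda$ and $B'=\nabla_XB=F_{X^k}/\lambda$. Since $\omega(X^{k-1})=1-\omega_1$, we have $P_j\le(1+B^2/\delta_1^2)^{-1}$. By \eqref{eq:jacobi}, $\|[B,B']\|\le C/\lambda\le C\delta_1^2$. Insert \eqref{eq:duhamel} in $\arctan x=\int_0^\infty e^{-\tau}\tau^{-1}\sin(\tau x)d\tau$. For $\Theta=\arctan(B/\delta_1)$ this gives
\[
 \nabla_X\Theta=\delta_1^{-1}(1+B^2/\delta_1^2)^{-1}B'+O(1).
\]
Let $w=g(B')v$, where $g$ is smooth and $g(x)=1/x$ for $|x|\ge c$. Then $\|w\|_X\le C$ and $\|B'w-v\|\le C/\lambda$. Moreover $\scal{(\nabla_X\Theta)w}{v}=-\scal{\Theta w}{Xv}-\scal{\Theta Xw}{v}$ is bounded. The first inequality in \eqref{eq:average} follows, and the second is symmetric.

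\emph{Step 2.} Put $a_0=1$ and $a_{j+1}=\chi_*^ja_j$. Then
\begin{equation}\label{eq:chain}
 \scal uv=\sum_{j<j_1}\sum_{I\in\cW}\scal{\chi_I^ja_ju}{\chi_I^ja_jv}+\scal{a_{j_1}u}{a_{j_1}v}.
\end{equation}
The function $a_j$ is regular at scale $j$, uniformly in $j$. Indeed its factors have norm at most $1$, and the derivatives of $\chi_*^i$ at scale $j$ decay geometrically in $j-i$. Regularity at scales $j$ and $j-1$ are equivalent. So $e=\chi_I^ja_j$ has the form $b_1P_{j-1}b_2$, with $b_1,b_2$ regular at both scales. Lemma \ref{lem:calc}(4) and \eqref{eq:average} give
\begin{equation}\label{eq:size2}
 \|eu\|+\delta_2\|Y(eu)\|\le C\delta_2^{1/2},\qquad\|ev\|+\delta_1\|X(ev)\|\le C\delta_1^{1/2}.
\end{equation}
The same holds for $a_j$ in place of $e$, for $j\le j_1$. Since $\delta_1\delta_2=(M_j/\lambda)^{1/D}$, the last term of \eqref{eq:chain} is $O(\lambda^{-1/2D})$.

\emph{Step 3.} Fix $j<j_1$ and $I\in\cW$. We show that, for some fixed $c'>0$,
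\begin{equation}\label{eq:ell}
 \|\mathbf 1_{[-c'M,c'M]}(\delta^JF_J)\,eu\|\le C\delta_2^{1/2}/M,\qquad J\in\{X^k,Y^l,I\}.
\end{equation}
Take $c'=\min(c/2,c_0/4)$. Let $g_J=g(\delta^JF_J/M)$, where $g\in C_c^\infty((-2c',2c'))$ is real and equal to $1$ on $[-c',c']$. It suffices to estimate $g_Jeu$.

If $J=X^k$ or $Y^l$, then $\delta^JF_J/M=F_J/\lambda$ is regular. So $g_J$ and $M[g_J,b_i]$ are regular, and Lemma \ref{lem:calc}(4) gives $\|[g_J,e]u\|\le CM^{-1}\|P_{j-1}^{1/2}u\|$. Also $\|g_Ju\|\le C/\lambda\le C\delta_2^{1/2}/M$. This proves \eqref{eq:ell} for these two words.

If $J=I$, let $\varphi=\vartheta(\Pi_{II})$, at scale $j$. We have $[g_I,\varphi]=O(1/M)$, $\|\Pi_{II}\varphi w\|\ge c_0\|\varphi w\|$ and $\|\Pi_{II}g_Iw\|\le2c'\|g_Iw\|$. Hence
\[
 c_0\|\varphi g_I\|\le\|\Pi_{II}g_I\varphi\|+C/M\le2c'\|g_I\varphi\|+C/M .
\]
As $\|\varphi g_I\|=\|g_I\varphi\|$, this norm is $O(1/M)$. Since $eu=\varphi Z^{-1/2}a_ju$, we get \eqref{eq:ell}.

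\emph{Step 4.} The point $(D,D)$ is interior to the segment joining $\deg X^k$ to $\deg Y^l$, and $\deg I$ lies strictly below the line through them. So the triangle they form contains $(D',D')$ for some $D'<D$, which can be chosen independently of $I\in\cW$. Apply Theorem \ref{thm:polygon} at scale $j$, with $M_j$ in place of $\lambda$ and $\cI=\{X^k,Y^l,I\}$. Its hypothesis concerns only long words, so it follows from \eqref{eq:H1}. By \eqref{eq:size2} and \eqref{eq:ell},
\[
 |\scal{eu}{ev}|\le C_\eps M_j^{\eps-\frac1{2D'}}(\delta_1\delta_2)^{1/2}=C_\eps\lambda^{-\frac1{2D}}M_j^{\eps+\frac1{2D}-\frac1{2D'}} .
\]
For small $\eps$ the last exponent is negative, and we can sum over $j$.
\end{proof}

\section{Oscillatory integral operators}\label{sec:oio}

Let $S$ be a real smooth function near $0\in\RR^d\times\RR^d$, and consider, for large $\lambda$,
\begin{equation}\label{eq:T}
 T_\lambda f(x)=\int e^{i\lambda S(x,z)}a(x,z)f(z)\,dz .
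\end{equation}
The amplitude may depend on $\lambda$. It is bounded in $C^\infty$ and supported in a sufficiently small neighborhood of $0$. We call it \emph{elliptic} if $|a(0)|$ is bounded below. Corank, types and the number $D$ refer to the maps $\pi_L=(x,S_x)$ and $\pi_R=(z,-S_z)$ at $0$.

\begin{thm}\label{thm:oio}
Let $\kappa$ be the corank, and put $\mathcal N(\lambda)=\lambda^{d/2}\|T_\lambda\|_{L^2\to L^2}$. In the lower bounds, assume that $a$ is elliptic.
\begin{enumerate}
\item $c\lambda^{\kappa/6}\le\mathcal N(\lambda)\le C\lambda^{\kappa/2}$.
\item If $\kappa\le1$, then $c_\eps\lambda^{\frac12-\frac1{2D}-\eps}\le\mathcal N(\lambda)\le C_\eps\lambda^{\frac12-\frac1{2D}+\eps}$ for every $\eps>0$.
\item If $\kappa\le1$ and the types are at most $k,l\in\{1,2,\dots,\infty\}$, then $\mathcal N(\lambda)\le C\lambda^{\ell(k,l)}$.
\end{enumerate}
\end{thm}

We use two known cases of the upper bounds: $\mathcal N(\lambda)=O(1)$ if $\kappa=0$ \cite{Ho73}, and $\mathcal N(\lambda)=O(\lambda^{1/4})$ if one projection has type $1$, that is, is a fold \cite{GSfold}. They are uniform in $a$ by the Banach--Steinhaus theorem.

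Assertion (1) is classical. For the upper bound, freeze $\kappa$ variables on each side so that the remaining mixed Hessian is invertible. For the lower bound, make linear changes of variables and remove functions of $x$ alone and of $z$ alone, so that $S=x'\cdot z'+O(|x|^3+|z|^3)$ with $x',z'\in\RR^{d-\kappa}$. Then test on the characteristic function of a box with $d-\kappa$ sides $c\lambda^{-1/2}$ and $\kappa$ sides $c\lambda^{-1/3}$. In the rest of this section $\kappa=1$.

\subsection{The associated connection}
Write $x=(x',s)$ and $z=(z',t)$, with $\det S_{x'z'}\ne0$. Let $\cH=L^2(\RR^{d-1})$, and let $U(s,t)$ be the operator on $\cH$ with kernel $\lambda^{(d-1)/2}e^{i\lambda S}a$. It is uniformly bounded, and
\[
 \lambda^{(d-1)/2}T_\lambda f(s)=\int U(s,t)f(t)\,dt .
\]
With $\xi'=S_{x'}$, the functions $(s,t,x',\xi')$ are local coordinates. We write $(0,0,w_0)$ for the base point. In these coordinates $S_s=q(s,t,x',\xi')$, and we extend $q$ to a real compactly supported function. Let $H_q=q_{\xi'}\partial_{x'}-q_{x'}\partial_{\xi'}$. Since $\pi_L=(x',s,\xi',q)$, we can take $h=\partial_tq$, and $\partial_t$ is a kernel field for $\pi_L$. Differentiation of $S_s=q(s,t,x',S_{x'})$ shows that $\partial_s-H_q$ annihilates $z$ and $S_{z'}$ and sends $S_t$ to $h$. So it is a kernel field for $\pi_R$. We define the $h_I$ by means of these two fields.

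Let $\Op$ be the semiclassical Weyl quantization with parameter $1/\lambda$. We refer to \cite{Zw} for its standard properties. Consider the connection
\[
 X=\partial_t,\qquad Y=\partial_s-iQ,\qquad Q=\lambda\Op(q).
\]
The symbolic calculus, and the action of pseudodifferential operators on oscillatory functions, give
\begin{equation}\label{eq:model}
 F_I=\lambda\Op(h_I)+O(1),\qquad\partial_sU=iQU+O(1).
\end{equation}
Let $\Psi=\Op(\psi)$, where $\psi(s,t,x',\xi')$ is real, has small support, and equals $1$ near $\supp a$. Then $\Psi U=U+O(1/\lambda)$.

Suppose that $B=\Op(b)+O(1/\lambda)$ is self-adjoint, and that $\pm b\ge4c$ on a fixed neighborhood of $\supp\psi$. Then $E=\mathbf 1_{[-c,c]}(B)$ satisfies
\begin{equation}\label{eq:micro}
 E\Psi=O(1/\lambda),\qquad EU=O(1/\lambda).
\end{equation}
Indeed, modifying $b$ away from $\supp\psi$ gives an operator $\tilde B$ with $\pm\tilde B\ge2c$ and $B\Psi=\Psi\tilde B+O(1/\lambda)$. So $E\Psi=(EB)(E\Psi)\tilde B^{-1}+O(1/\lambda)$, and the first term on the right has norm at most $\frac12\|E\Psi\|$.

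\subsection{Upper bounds}
\begin{proof}[Proof of the upper bounds in (2) and (3)]
Let $f,g\in C_c^\infty(\RR^d)$ have $L^2$ norm one, and put $u=U(s,t)f(t)$, $v=\Psi(s,t)g(s)$. By \eqref{eq:model}, $\|u\|_Y$ and $\|v\|_X$ are bounded, $\|F_I\|\le C_I\lambda$, and
\[
 \lambda^{(d-1)/2}\scal{T_\lambda f}{g}=\scal uv+O(1/\lambda).
\]
Given finitely many words with $h_I(0,0,w_0)\ne0$, \eqref{eq:micro} shows that $E_Iu$ and $E_Iv$ are $O(1/\lambda)$ if the supports are small. If $D<\infty$, Theorem \ref{thm:polygon}, applied to words representing the vertices of the polygon, gives (2). If $D=\infty$, we use (1).

Since $\ell(k,l)$ is increasing in $k$ and $l$, we may assume in (3) that $k,l$ are the exact types. If both are finite, we apply Theorem \ref{thm:endpoint}, whose exponent satisfies $\frac12-\frac1{2D}=\ell(k,l)$. If both are infinite, we use (1). Up to taking adjoints, and in view of \cite{GSfold}, there remains the case $k=\infty$, $2\le l<\infty$. As in \cite{GScusp}, we reduce it to two-sided estimates of type $l-1$ by squaring the operator.

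Fix $t\ne t'$ near $0$, with $\mu=\lambda|t-t'|\ge1$. On a new plane with coordinates $\sigma_1,\sigma_2$, put $s=\sigma_1+\sigma_2$ and
\[
 \tilde X=\partial_{\sigma_1}-iQ(s,t'),\quad\tilde Y=\partial_{\sigma_2}-iQ(s,t),\quad\tilde u=\beta(\sigma_1)u(s,t),\quad\tilde v=\beta(\sigma_1)u(s,t'),
\]
where $\beta\in C_c^\infty(\RR)$ has $L^2$ norm one. The curvature is $\tilde F=-[\tilde Y,Q(s,t')-Q(s,t)]$. By the symbolic calculus,
\[
 \tilde F_I=\lambda(t-t')\big(\Op(b_I)+O(1/\lambda)\big),\qquad b_I=h_{Y^{|I|+1}}+O(t-t'),
\]
where the $b_I$ are bounded in $C_c^\infty$. So $\|\tilde F_I\|\le C_I\mu$, and \eqref{eq:micro} applies to $\tilde F_I/\mu$ when $|I|=l-1$. Also $\|\tilde u\|_{\tilde Y}\le C\|f(t)\|$ and $\|\tilde v\|_{\tilde X}\le C\|f(t')\|$. Theorem \ref{thm:endpoint}, with parameter $\mu$ and both types equal to $l-1$, gives
\[
 \Big|\int\scal{u(s,t)}{u(s,t')}_\cH\,ds\Big|=|\scal{\tilde u}{\tilde v}|\le C(\lambda|t-t'|)^{-\frac1{l+1}}\|f(t)\|\|f(t')\| .
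\]
This bound is trivial when $\mu<1$. The singularity is integrable, so integration in $t,t'$ yields $\lambda^{d-1}\|T_\lambda f\|^2\le C\lambda^{-1/(l+1)}$. This is the desired estimate, as $\frac12-\frac1{2l+2}=\ell(\infty,l)$.
\end{proof}

\subsection{Lower bound}
\begin{proof}[Proof of the lower bound in (2)]
Take a supporting line of the polygon at $(D,D)$ and increase its coefficients slightly. This gives $\omega_1,\omega_2>0$ with $\omega_1+\omega_2\le1/D+\eps$, such that $h_I(0,0,w_0)=0$ whenever $\omega(I)<1$. If $D=\infty$, any small $\omega$ will do.

The bracket of the two kernel fields is $-H_h$, and $[V,H_g]=H_{Vg}$ for each of them. So $H_{h_I}$ is, up to sign, an iterated bracket of the kernel fields of bidegree $\deg I$. Therefore $\{h_I,h_J\}$ is a linear combination of the $h_L$ with $\omega(L)=\omega(I)+\omega(J)$. Lemma \ref{lem:darboux} thus applies at $w_0$ to the functions $h_I(0,0,\cdot)$ with $\omega(I)<1$.

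In the coordinates it provides, let $\varphi_0$ be the $L^2$ normalization of $\exp(-\frac12\sum\lambda^{2\nu_i}x_i^2)$. A symbol $b$ of order at least $\nu$ at the origin satisfies $\|\Op(b)\varphi_0\|\le C\lambda^{-\nu}$. Indeed, conjugation by a dilation turns $\varphi_0$ into a fixed Gaussian, and $\Op(b)$ into the ordinary Weyl quantization of $b(\lambda^{-\nu_i}x_i,\lambda^{\nu_i-1}\xi_i)$. By Taylor's formula, every derivative of this function is $O(\lambda^{-\nu})$ times a fixed polynomial.

The change of Darboux coordinates is quantized by a unitary operator, for which Egorov's theorem holds near $w_0$ with an error $O(1/\lambda)$ \cite[Chapter 11]{Zw}. We get a unit vector $\varphi\in\cH$ such that
\begin{equation}\label{eq:quasi}
 \|F_I(0,0)\varphi\|\le C_I\lambda^{\omega(I)}
\end{equation}
and $\|(\Op(b)-b(w_0))\varphi\|\to0$ for bounded families of symbols $b$. For $\omega(I)\ge1$, \eqref{eq:quasi} is trivial. If $d=1$, we simply take $\varphi=1$.

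Let $v(s,t)=v(s)$ solve $Yv=0$ on the line $t=0$, with $v(0)=\varphi$. On that line $Y(F_Iv)=F_{YI}v$, and everywhere $X(F_Iv)=F_{XI}v$. By descending induction on $\omega(I)$, first on the line and then in the $t$ direction, \eqref{eq:quasi} propagates to
\[
 \|F_Iv\|\le C_I\lambda^{\omega(I)}\qquad\text{for }|t|\le\lambda^{-\omega_1},\ |s|\le\lambda^{-\omega_2}.
\]
Put $\delta_i=\eta\lambda^{-\omega_i}$ with $\eta$ small, and let $0\le t\le\delta_1$, $0\le s\le\delta_2$. From $\partial_tYv=-iFv$ we get $\|Yv\|\le C\eta^2/\delta_2$. By \eqref{eq:model}, $\partial_s(U^*v)=U^*Yv+O(1)$. Hence
\[
 \|U(s,t)^*v(s)-U(0,t)^*\varphi\|\le C\eta^2+C\delta_2 .
\]
Now $UU^*$ is pseudodifferential, with principal symbol $(2\pi)^{d-1}|a|^2/|\det S_{x'z'}|$. So $\|U(0,t)^*\varphi\|$ is bounded below, independently of $\eta$. For small $\eta$ and large $\lambda$ it follows that $\|\int_0^{\delta_2}U(s,t)^*v(s)ds\|\ge c\delta_2$ for $0\le t\le\delta_1$. Testing $T_\lambda^*$ on $\mathbf 1_{[0,\delta_2]}v$, we conclude that
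\[
 \lambda^{(d-1)/2}\|T_\lambda\|\ge c(\delta_1\delta_2)^{1/2}\ge c_\eps\lambda^{-\frac1{2D}-\eps}.\qedhere
\]
\end{proof}

\section{Continuity of Fourier integral $G$-operators}\label{sec:gpd}

\begin{thm}\label{thm:main}
Let $\Lambda$ be a non-empty local $G$-relation, and let $\kappa$ be the maximal corank of $r_\Gamma|_\Lambda$.
\begin{enumerate}
\item If $\kappa\le1$, then $\ell(\Lambda)=\sup_{p\in\Lambda}\big(\frac12-\frac1{2D(p)}\big)$.
\item If $\kappa\le1$, and $r_\Gamma|_\Lambda$, $s_\Gamma|_\Lambda$ have everywhere types at most $k,l\in\{1,2,\dots,\infty\}$, then $\cF^{-\ell(k,l)}(\Lambda)\subset\cM(C^*(G))$.
\item In general, $\kappa/6\le\ell(\Lambda)\le\kappa/2$ and $\cF^{-\kappa/2}(\Lambda)\subset\cM(C^*(G))$. In particular, $\cF^0(\Lambda)\subset\cM(C^*(G))$ if and only if $\Lambda$ is locally invertible.
\end{enumerate}
Moreover $\cF^m(\Lambda)\subset C^*(G)$ if $m<-\kappa/2$, or if $\kappa\le1$ and $m<-\ell(\Lambda)$. All these statements also hold for the reduced algebra $C_r^*(G)$.
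\end{thm}

We do not assume that $\Lambda$ is a family $G$-relation in the sense of \cite{LV}, so the operators induced on the fibers $G_x=s^{-1}(x)$ need not be Fourier integral operators. We will let them act on the whole manifold $G$, where the relevant canonical relation is \eqref{eq:C}.

For a function $f$ on $G$, let $f_x$ be the operator on $L^2(G_x)$ with kernel $f(\gamma\eta^{-1})$. The following local form of Fell's absorption principle deals with the full norm.

\begin{lem}\label{lem:fell}
Let $L\subset G$ be compact, and let $\chi\in C_c^\infty(G)$ satisfy $\int_{G^x}\chi=1$ for $x\in s(L)$. Then $\|f\|_{C^*(G)}\le C\sup_x\|f_x\chi\|$ for every $f\in C_c^\infty(G)$ supported in $L$.
\end{lem}
\begin{proof}[Proof of the lemma]
By Renault's disintegration theorem \cite{Re}, the coefficients of a non-degenerate separable representation of $C^*(G)$ have the form
\[
 \int_Gf(\gamma)\scal{U_\gamma\xi(s(\gamma))}{\xi'(r(\gamma))}\,\Delta(\gamma)^{1/2}d\nu(\gamma).
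\]
Here $\mu$ is a quasi-invariant measure on $G^{(0)}$, and $U$ is a unitary representation of $G$ on a measurable Hilbert field. The measure $\nu$ is the integral of the Haar measures of the $G_x$ with respect to $\mu$. Its image by the inversion is $\Delta\nu$, and $\Delta$ is multiplicative. Put $\tilde\xi(\eta)=\Delta(\eta)^{1/2}U_\eta^{-1}\xi(r(\eta))$. Its $L^2(\nu)$ norm over a compact set is at most $C\|\xi\|$. The substitution $\gamma\mapsto\gamma\eta$ shows that the coefficient equals
\[
 \int d\mu(x)\iint_{G_x\times G_x}f(\gamma\eta^{-1})\chi(\eta)\scal{\tilde\xi(\eta)}{\tilde\xi'(\gamma)}\,d\gamma\,d\eta .
\]
Here $\gamma$ and $\eta$ stay in fixed compact sets, so this is at most $C\sup_x\|f_x\chi\|\,\|\xi\|\|\xi'\|$.
\end{proof}

\begin{proof}[Proof of the theorem]
By a partition of unity, it suffices to study \eqref{eq:A} when $a$ is supported in a small conic neighborhood of a critical point. Let $p\in T^*_{\gamma_0}G$ be the corresponding point of $\Lambda$, and let $\chi$ be supported near the unit $s(\gamma_0)$. Choose coordinates $\gamma=(x,y)$ near $\gamma_0$ and $\eta=(x,y')$ near $s(\gamma_0)$, in which the source map is $x$. Write $A=\sum A_\lambda$, where $\lambda$ is dyadic and $A_\lambda$ is localized to $|\theta|\sim\lambda$. Up to smooth density factors, the family $((A_\lambda)_x\chi)_x$ is a single operator $B_\lambda$ on $L^2(\RR^n)$:
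\[
 B_\lambda f(x,y)=\int A_\lambda(\gamma\eta^{-1})\chi(\eta)f(x,y')\,dy'.
\]
Its norm is the supremum of the norms on the fibers.

\emph{Step 1: frequency localization.} Since $r_\Gamma(p)$ and $s_\Gamma(p)$ are non-zero, the gradients of $\phi(\gamma\eta^{-1},\theta)$ in $y$ and in $y'$ are both comparable to $|\theta|$. Integration by parts gives
\begin{equation}\label{eq:LP}
 B_\lambda=\beta_1(D_y/\lambda)B_\lambda\beta_1(D_{y'}/\lambda)+O(\lambda^{-\infty})
\end{equation}
for a cutoff $\beta_1$ supported in an annulus. So finite sums of the $B_\lambda$ have norm at most $C+C\sup\|B_\lambda\|$.

Let $\mathsf E_j$, $j\in\mathbb Z^{n_0}$, be the spectral projection of $D_x$ on $\lambda(j+[0,1)^{n_0})$. As $B_\lambda$ commutes with multiplication by $e^{i\lambda j\cdot x}$, the norm of $\mathsf E_{i+j}B_\lambda\mathsf E_i$ does not depend on $i$. Hence $\|B_\lambda\|\le\sum_j\|\mathsf E_jB_\lambda\mathsf E_0\|$. Integration by parts in $x$ shows that the terms with $|j|\ge C$ are $O((\lambda|j|)^{-\infty})$. With \eqref{eq:LP}, we find $\beta\in C_c^\infty(\RR^n)$ such that
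\begin{equation}\label{eq:compact}
 \|B_\lambda\|\le C\|B_\lambda\beta(D/\lambda)\|+O(\lambda^{-\infty}).
\end{equation}

\emph{Step 2: normal form.} After the substitution $\theta\mapsto\lambda\theta$, the kernel of $B_\lambda\beta(D/\lambda)$ at $(\gamma,z)$ is
\begin{equation}\label{eq:kernel}
 \lambda^{m+(n+N')/2}\int e^{i\lambda(\phi(\gamma\eta^{-1},\theta)+(\eta-z)\cdot\zeta)}\,b\,d\theta\,dy'\,d\zeta .
\end{equation}
Here $N'=N+(n-n_0)+n$ is the number of integration variables, and $b$ is bounded in $C^\infty$ and compactly supported in $(\gamma,\theta,y',\zeta)$. The critical set is given by $\phi_\theta=0$, $\eta=z$ and $\zeta_{y'}=-\partial_{y'}\phi$. The phase is non-degenerate, because $\phi$ is and $(x,y,y')\mapsto\gamma\eta^{-1}$ is a submersion.

Let $\xi$ be the derivative of the phase in $\gamma$. On the critical set, $\xi\,d\gamma$ and $d\phi(\gamma\eta^{-1},\theta)+\zeta\,d\eta$ agree on vectors tangent to $\{s(\gamma)=s(\eta)\}$. By the definition of the product in $T^*G$, this says that $(\gamma,\xi)=(\gamma\eta^{-1},\phi_\gamma)\cdot(\eta,\zeta)$. So the phase parametrizes the relation $\cC$ of \eqref{eq:C}.

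Away from the critical set, \eqref{eq:kernel} is negligible. Near a point of $\cC$ we use the standard reduction described in \cite[Section 1.2]{GSsurvey}. A Lagrangian subspace is transverse to some coordinate Lagrangian subspace. So, after unitary partial semiclassical Fourier transforms on both sides, the relation is locally generated by a function $S$. Stationary phase then removes all the integration variables. It turns the localized operator into $\lambda^{m+n/2}T_\lambda+O(\lambda^{-\infty})$, where $T_\lambda$ is of the form \eqref{eq:T} with $d=n$. The new amplitude is elliptic if $|b|$ is bounded below at the given point. By Proposition \ref{prop:C}, the corank, types and polygon of $S$ are those of $\Lambda$ at the corresponding point.

\emph{Step 3: upper bounds.} Take $\chi$ as in Lemma \ref{lem:fell}. In case (1), let $\ell$ be any number larger than the stated supremum. Let $\ell=\ell(k,l)$ in case (2), and $\ell=\kappa/2$ in case (3). A finite partition of unity in \eqref{eq:kernel}, Theorem \ref{thm:oio} and \eqref{eq:compact} give $\|B_\lambda\|\le C\lambda^{m+\ell}$. If $m\le-\ell$, then by \eqref{eq:LP} and Lemma \ref{lem:fell} the partial sums of $\sum A_\lambda$ are bounded in $C^*(G)$. For $f\in C_c^\infty(G)$, integration by parts shows that $A_\lambda*f$ and $f*A_\lambda$ are uniformly $O(\lambda^{-\infty})$, with fixed compact supports. So the series converges strictly, and $A\in\cM(C^*(G))$. If $m<-\ell$, it converges in norm and $A\in C^*(G)$. These conclusions pass to the quotient $C_r^*(G)$.

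\emph{Step 4: lower bounds.} Fix $p\in\Lambda$ and let $q=s_\Gamma(p)$, regarded as a unit of $T^*G$. Take $a$ elliptic at $p$, with small conic support. Take $\chi$ and $\beta$ with small supports, equal to $1$ at the base point and at the covector of $q$ respectively. If $A$ is a multiplier of $C^*(G)$ or of $C_r^*(G)$, the operators $A_x$ are uniformly bounded. So $\sum_{\lambda'}B_{\lambda'}\beta(D/\lambda)$ is bounded uniformly in $\lambda$. By \eqref{eq:LP}, only the terms with $\lambda'\sim\lambda$ matter, and their sum has the form \eqref{eq:kernel}. Since $s_\Gamma(p)\ne0$, the support conditions confine it to a small neighborhood of $(p,q)$ in $\cC$. By Step 2, $\lambda^m\mathcal N(\lambda)$ is bounded for an elliptic amplitude. The lower bounds of Theorem \ref{thm:oio} now give $-m\ge\kappa(p)/6$, where $\kappa(p)$ is the corank at $p$, and $-m\ge\frac12-\frac1{2D(p)}$ if $\kappa(p)\le1$.
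\end{proof}

\section{Examples}\label{sec:ex}

\begin{exam}\rm
For the pair groupoid of a manifold, $\cM(C^*(G))$ is the algebra of bounded operators on $L^2$. Composing with elliptic pseudodifferential operators, we see that a Fourier integral operator of order $m$, of corank at most one and with types at most $k,l$, maps $H^\sigma_{\rm comp}$ to $H_{\rm loc}^{\sigma-m-\ell(k,l)}$.

Two families of operators of order $-1/2$ in dimension $d\ge3$ are described in \cite[Section 2.3]{GSsurvey}. Small variable coefficient perturbations of the convolution with a non-degenerate curve have both types at most $d-2$. They therefore gain $1/d$ derivatives. X-ray transforms restricted to well-curved line complexes have one type at most $d-2$, and gain $1/(2d-2)$ derivatives. Both estimates are stated there as conjectures, known for $d\le4$ and $d\le5$ respectively.
\end{exam}

\begin{exam}\rm
In the pair groupoid of $\RR^2$, let $\Lambda$ be the conormal bundle, without its zero section, of
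\[
 x_2-z_2=x_1z_1^{k+1}+x_1^{l+1}z_1,
\]
where a monomial with an infinite exponent is omitted. We can take $h=(k+1)z_1^k+(l+1)x_1^l$, and $X,Y$ act on it as $\partial_{z_1},\partial_{x_1}$. The types are at most $k,l$, and \eqref{eq:loss} gives $\ell(\Lambda)=\ell(k,l)$. So Theorem \ref{thm:main}(2) is optimal for every $k,l$.
\end{exam}

\begin{exam}\rm
Let $G$ be the group $\RR^{\kappa+1}$, so that a compactly supported distribution is a multiplier exactly when its Fourier transform is bounded. The conormal bundle of a hyperplane has corank $\kappa$ and loss $\kappa/2$. That of the hypersurface $x_0=x_1^3+\dots+x_\kappa^3$ has maximal corank $\kappa$, and loss $\kappa/6$ by van der Corput's lemma in each variable. So both bounds of Theorem \ref{thm:main}(3) are attained.
\end{exam}

\begin{exam}\rm
On the fibered pair groupoid $\RR^2\times\RR$, Lescure and Vassout \cite[Section 5.1]{LV} use the phase $(x_1-x_2)\theta_1+(x_1^2-z)\theta_2$ to build a Fourier integral $G$-operator which is not a family of ordinary Fourier integral operators. On its Lagrangian, the range map is $(x,\theta_1,\theta_2)\mapsto(x,x^2,\theta_1+2x\theta_2)$. The corank is one everywhere, so $h=0$ and $D=\infty$. The loss is exactly $1/2$, and it is attained.
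\end{exam}

\end{document}
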